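\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cD}{\mathscr D}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathscr M}
\newcommand{\cR}{\mathscr R}
\newcommand{\cS}{\mathscr S}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Kato's square root estimate in every UMD space]
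{Conical square functions and Kato's square root estimate in every UMD space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=-\Div A\nabla$ be an elliptic operator or system on $\R^n$ with
bounded measurable complex coefficients. We prove that Kato's estimate
$\|\sqrt Lu\|\eqsim\|\nabla u\|$ holds in $L^p(\R^n;X)$ for every UMD
space $X$, in the same open range of $p$ as for scalar functions. The
same is true of Meyers' gradient estimate and of the $H^\infty$-calculi
of $L$ and of the first order operators $DB$. No $R$-boundedness is
assumed, and no relation is required between the geometry of $X$ and the
ellipticity of $A$. These results follow from a conical square function
estimate, which identifies the vector-valued Hardy spaces of Hyt\"onen,
van Neerven and Portal with subspaces of $L^p(\R^n;X)$. Its proof combines
a corona decomposition with a compactness argument from homogenisation.
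\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a bounded, measurable, uniformly accretive matrix on $\R^n$,
and let $L=-\Div A\nabla$. The solution of Kato's problem \cite{AHLMT}
and its extension to $L^p$ (see \cite{Aus}) give
\begin{equation}\label{eq:scalar}
 \|\sqrt Lu\|_{L^p(\R^n)}\eqsim\|\nabla u\|_{L^p(\R^n)},
 \qquad p_-(L)<p<q_+(L).
\end{equation}
Here $p_-(L)<2<p_+(L)$ are the limiting exponents for the boundedness of
the semigroup $e^{-tL}$, and $q_-(L)<2<q_+(L)$ will denote those for
$\nabla L^{-1}\Div$. No larger open interval is possible in
\eqref{eq:scalar}, and $q_+(L)$ can be arbitrarily close to $2$.

For $A=I$, the estimate extends to $X$-valued functions precisely when
$X$ is a UMD space. This rests on the smoothness of the Riesz kernels.
For rough $A$ there are no such kernel bounds, and even the Lax--Milgram
estimate in $L^2$ has no evident $X$-valued counterpart. Hyt\"onen,
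M$^{\rm c}$Intosh and Portal \cite{HMP} reduced the vector-valued Kato
problem, for a class of UMD spaces, to the $R$-boundedness in
$L^p(\R^n;X)$ of certain resolvents, which remains a hypothesis in their
theorem. Hyt\"onen, van Neerven and Portal \cite{HNP} obtained an
unconditional statement by changing the norm. They proved Kato's
estimate, for all $A$ and all UMD spaces, in Hardy spaces defined by
conical square functions adapted to $L$, and they identified these
spaces with $L^p(\R^n;X)$ for the Laplacian.

For $X=\C$, the identification of such Hardy spaces is by now well
understood \cite{AE,AS,FMP,HMM}. The vector-valued results known to us
for general $A$ restrict $X$ in terms of the critical exponents. Weighted
inequalities give $\ell^r$-valued estimates when $r$ lies in the same
interval as $p$ \cite{AM}, and extrapolation extends this to function
lattices with matching convexity and concavity \cite{LN}.

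We show that no such restriction is needed. For \emph{every} $A$ and
\emph{every} UMD space $X$,
\begin{equation}\label{eq:kato}
 \|\sqrt Lu\|_{L^p(\R^n;X)}\eqsim\|\nabla u\|_{L^p(\R^n;X^n)},
 \qquad p_-(L)<p<q_+(L).
\end{equation}
In this range the Hardy norms of \cite{HNP} are equivalent to Bochner
norms, and $L$ has an $H^\infty$-calculus on $L^p(\R^n;X)$ for
$p_-(L)<p<p_+(L)$ (Theorem \ref{thm:kato}). We also treat the first order
operators $DB$ with a full accretive matrix $B$, which govern elliptic
boundary value problems in a half-space. Such an operator has an
$H^\infty$-calculus on $X$-valued $L^p$ if and only if its Hodge
projection is bounded on scalar $L^p$ (Theorem \ref{thm:calculus}). This
is always the case for $p=2$.

The reason is that an arbitrary elliptic equation is regular at most
scales and locations. After recalling some tools in Section
\ref{sec:prelim} and proving local estimates in Section \ref{sec:local},
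we construct in Section \ref{sec:corona} matrices $\Phi$ of local
solutions whose averages stay close to the identity. They need to be
renewed only on a Carleson family of cubes. Between two renewals, every
solution is $\Phi$ times a vector which is H\"older continuous in the
sense of Campanato. This gives the \emph{pointwise} bounds on which
martingale arguments in UMD spaces depend. The limited integrability of
solutions is felt only on the Carleson family, where the triangle
inequality suffices and the geometry of $X$ plays no role. The resulting
square function estimate is proved in Section \ref{sec:main} and applied
in Sections \ref{sec:hardy} and \ref{sec:div}.

Several ingredients are borrowed. The first stopping time in Section
\ref{sec:corona} is that of the local $T(b)$ theorems
\cite{AHLMT,Chr}, and corona decompositions are used as in \cite{DS}.
The regularity argument is the compactness method of Avellaneda and Lin
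\cite{AL}, together with the div-curl argument of Murat and Tartar
\cite{MT} and the intrinsic excess of Gloria, Neukamm and Otto
\cite{GNO}. Twisted martingales go back to \cite{CJS}, and the route from
conical square functions to functional calculus is the one proposed in
\cite{HNP}.

To our knowledge, the results are new even for $p=2$ and $X=\ell^r$. For
example, the finite energy solutions of $\Div A\nabla u_j=\Div F_j$
satisfy
\[
 \Big\|\Big(\sum_j|\nabla u_j|^r\Big)^{1/r}\Big\|_{L^2}
 \lesssim\Big\|\Big(\sum_j|F_j|^r\Big)^{1/r}\Big\|_{L^2}
 \qquad\text{for all }1<r<\infty,
\]
although the scalar estimate in $L^r$ may fail for any given $r\ne2$.
The case $A=I$ shows that the UMD assumption cannot be weakened. We
assume pointwise accretivity throughout and do not treat systems which
only satisfy a G{\aa}rding inequality.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a complex UMD space. Each $X$-valued function to which
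we apply an operator takes values in a finite-dimensional subspace, and
the constants do not depend on that subspace. We write $\|\cdot\|_p$ for
all scalar and Bochner $L^p$-norms on $\R^n$. A dot denotes the
\emph{bilinear} product $f\cdot g=\sum f_ig_i$.

Let $(\gamma_j)$ be independent standard complex Gaussian variables on a
probability space $\Omega$. For a finite rank operator $T$ from a Hilbert
space with orthonormal basis $(e_j)$ to $X$, put
$\|T\|_\gamma=\|\sum\gamma_jTe_j\|_{L^2(\Omega;X)}$. This norm has the
ideal property $\|TS\|_\gamma\le\|T\|_\gamma\|S\|$. We identify
$F\in L^2(\mu;\C^N)\otimes X$ with the operator
$g\mapsto\int F\cdot g\ud\mu$. With $\ud\mu=\ud y\ud t/t^{n+1}$ and
$\Gamma(x)=\{(y,t):|x-y|<t\}$, the tent space norm of \cite{HNP} is
\[
 \|F\|_{T^{p,2}(X)}=\big\|x\mapsto\|1_{\Gamma(x)}F\|_\gamma\big\|_p.
\]
Fubini's theorem and H\"older's inequality give
\begin{equation}\label{eq:dual}
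 \Big|\iint F\cdot G\,\frac{\ud y\ud t}t\Big|
 \lesssim\|F\|_{T^{p,2}(X)}\|G\|_{T^{p',2}(X^*)}.
\end{equation}

For a cube $Q$ of side $\ell(Q)$ and $\nu\in\Z^n$, let
$Q\dotplus\nu=Q+\ell(Q)\nu$. The mean of $f$ on $Q$ is $\av f_Q$. We put
$\|f\|_{r,Q}=\av{\|f\|^r}_Q^{1/r}$ and
$M_rf(x)=\sup_{Q\ni x}\|f\|_{r,Q}$. For operators $T_Q:H_Q\to X$ on
Hilbert spaces $H_Q$, indexed by dyadic cubes, define
\[
 \tn{T_Q}_p=\Big\|x\mapsto
 \Big\|(h_Q)_Q\mapsto\sum_Q1_Q(x)T_Qh_Q\Big\|_\gamma\Big\|_p,
\]
where the operator acts on $\bigoplus H_Q$. For vectors $x_Q\in X$ we
take $H_Q=\C$, so that $\tn{x_Q}_p$ is the norm of
$\sum\gamma_Q1_Qx_Q$ in $L^p(L^2(\Omega;X))$. In this sum one may equally
use a single Gaussian for each generation. For infinite families we take
the supremum over finite subfamilies.

A \emph{step} is a map $Q\mapsto Q^\sharp$ which either selects the child
of $Q$ in a fixed position, or is given by $Q^\sharp=Q\dotplus\nu$ with a
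fixed $\nu$ of length one. Let $E_s$ denote averaging over the dyadic
cubes of side $s\in2^{\Z}$.

\begin{lemma}\label{lem:umd}
For $1<p<\infty$ the following estimates hold.
\begin{enumerate}
\item[\rm(a)] $\|\sum_s\gamma_sE_sg_s\|_p\lesssim\|\sum_s\gamma_sg_s\|_p$.
\item[\rm(b)] $\tn{x_{Q\dotplus\nu}}_p\lesssim\log(2+|\nu|)\,\tn{x_Q}_p$.
\item[\rm(c)] $\tn{\av g_{Q^\sharp}-\av g_Q}_p\lesssim\|g\|_p$ for every step.
\item[\rm(d)] $\tn{\beta_Q\av g_Q}_p\lesssim\|g\|_p$ if the scalars
$\beta_Q$ satisfy $\sum_{Q\subset P}|\beta_Q|^2|Q|\le|P|$ for all dyadic
cubes $P$.
\end{enumerate}
\end{lemma}

Part (a) is Bourgain's version of Stein's inequality \cite{Bou}. The
other parts are the building blocks of Figiel's $T(1)$ theorem
\cite{Fig}; see \cite[Sections 12.1 and 12.2]{HNVW}, and
\cite[Lemma 3.3]{HNP} for (b). For children, (c) is the unconditionality
of the Haar system. For neighbours it is dual to the boundedness of
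Figiel's operator, which sends an $L^\infty$-normalised Haar function on
$Q$ to $1_{Q^\sharp}-1_Q$. Part (d) is the boundedness of paraproducts
with scalar symbol.

A family $\cC$ of dyadic cubes is \emph{Carleson} if
$\sum_{Q\in\cC,Q\subset P}|Q|\lesssim|P|$ for all dyadic $P$.

\begin{lemma}\label{lem:carl}
If $\cC$ is Carleson, $u\ge0$ and $1<p<\infty$, then
$\sum_{S\in\cC}|S|\inf_Su\lesssim\int u$ and
\[
 \Big\|\sum_{S\in\cC}(\inf_Su)\sum_{Q\supseteq S}
 \Big(\frac{\ell(S)}{\ell(Q)}\Big)^{1/2}\frac{|S|}{|Q|}1_Q\Big\|_p
 \lesssim\|u\|_p.
\]
\end{lemma}

\begin{proof}
The cubes of $\cC$ contained in $\{u>\alpha\}$ have total measure at most
$C|\{u>\alpha\}|$. Integrating in $\alpha$ gives the first claim. The
integral of the function in the second claim against $\varphi\ge0$ is at
most $C\sum_S|S|\inf_S(uM_1\varphi)\lesssim\|u\|_p\|\varphi\|_{p'}$.
\end{proof}

We turn to the operators. Let $n,m\ge1$, $\C^N=\C^m\oplus\C^{mn}$, and
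\[
 D=\begin{pmatrix}0&-\Div\\ \nabla&0\end{pmatrix}.
\]
Let $B$ be a measurable $N\times N$ matrix on $\R^n$ with
$|B(x)|\le\Lambda$ and $\re B(x)\xi\cdot\bar\xi\ge\lambda|\xi|^2$, where
$\lambda>0$. Its transpose $B^T$ has the same properties. The closure
$\cR$ of the range of $D$ consists of the $L^2$ functions
$(h_0,\nabla u)$ with $u\in H^1_{\rm loc}$. The orthogonal projection
$\PP$ onto $\cR$ is built from Riesz transforms. It is therefore bounded
on $L^p(X^N)$, and $\|\nabla\PP w\|_p\lesssim\|Dw\|_p$, for $1<p<\infty$.

For $f\in L^2$, let $G_Bf$ be the unique $z\in\cR$ with $\PP Bz=\PP f$,
given by the Lax--Milgram lemma. The exponents $p\in(1,\infty)$ for which
$G_B$ is bounded in the scalar $L^p$-norm form an open interval
\[
 (q_-(B),q_+(B))\ni2.
\]
This follows from the Riesz--Thorin theorem and from \v Sne\u\i berg's
stability theorem \cite{Sne}, applied to $\PP B\PP+I-\PP$, whose inverse
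is $G_B+I-\PP$. For $p$ near $2$ there is a bound depending only on
$n,m,\lambda,\Lambda$, by Meyers' expansion
$G_B=\tau\sum_{j\ge0}(\PP(I-\tau B))^j\PP$ with $\tau=\lambda/\Lambda^2$.
Since $G_B^T=G_{B^T}$, we have $q_\pm(B^T)=q_\mp(B)'$.

The following facts about $L^2$ are contained in \cite{AAM,AKM}. The
operator $DB$ is bisectorial of some angle $\omega<\pi/2$. Fix
$\theta\in(\omega,\pi/2)$ and let $S_\theta$ be the open bisector of
angle $\theta$. Outside any bisector of angle greater than $\omega$, the
operators $(I-z^{-1}DB)^{-1}$ satisfy off-diagonal estimates of every
order $M$ at the scale $t=1/|z|$. For an operator $T$, this means
\[
 \|1_ET1_F\|_{L^2\to L^2}\lesssim(1+d(E,F)/t)^{-M}.
\]
Moreover, $DB$ has an $H^\infty(S_\theta)$-calculus on $\cR$. We let
$\phi(DB)$ vanish on the kernel of $DB$, so that $\phi=1$ gives the Hodge
projection $G_BB$. Finally,
\begin{equation}\label{eq:transpose}
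 \phi(DB)^T=\phi(B^TD)=B^T\phi(DB^T)(B^T)^{-1}.
\end{equation}

\section{Local estimates}\label{sec:local}

The space $X$ does not appear in this section or the next. Derivatives on
a cube are taken in the sense of distributions in its interior. For a
cube $U$, let
\[
 \cR(U)=\{(h_0,\nabla u):h_0\in L^2(U;\C^m),\ u\in H^1(U;\C^m)\}.
\]
This is a closed subspace of $L^2(U;\C^N)$. It contains the constants,
and it contains $Dw$ whenever $w,Dw\in L^2(U)$. Let $\cH^J(U)$ be the
Hilbert space of those $h\in\cR(U)$ for which $(DB)^jh\in L^2(U)$ for
$j=1,\dots,J$, with
\[
 \|h\|_{\cH^J(U)}^2=\sum_{j=0}^J\|(\ell(U)DB)^jh\|_{2,U}^2.
\]
Translations and dilations preserve $\lambda$, $\Lambda$ and the norms of
$G_B$, so we may argue at unit scale.

The \emph{potential} of $h=(h_0,\nabla u)\in\cR(U)$ is
$v=(u-\av u_U,\nabla\mathcal N*(1_Uh_0))$, where $\mathcal N$ is the
fundamental solution of $-\Delta$. It depends linearly on $h$ and, at
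unit scale,
\begin{equation}\label{eq:pot}
 Dv=h,\qquad\|v\|_{W^{1,a}(U)}\lesssim\|h\|_{L^a(U)}\quad(2\le a<\infty).
\end{equation}
For real $\eta\in C_c^\infty(U)$, the commutator $[D,\eta]$ is
multiplication by a bounded matrix. If $w,Dw\in L^2(U)$, integration by
parts gives
\begin{equation}\label{eq:parts}
 \int\eta\,w\cdot\bar h
 =\int\eta\,Dw\cdot\bar v-\int w\cdot\overline{[D,\eta]v}.
\end{equation}

\begin{lemma}\label{lem:rh}
If $2\le q<q_+(B)$, then $\|h\|_{q,2Q}\lesssim\|h\|_{\cH^n(3Q)}$ for
every cube $Q$.
\end{lemma}

\begin{proof}
Let $U'\Subset U$ be fixed concentric cubes, and let $2\le a\le b\le q$
with $1/a-1/b\le1/(2n)$. We claim that
\begin{equation}\label{eq:rhstep}
 \|h\|_{L^b(U')}\lesssim\|h\|_{L^a(U)}+\|DBh\|_{L^a(U)},
 \qquad h\in\cH^1(U).
\end{equation}
Take $\eta\in C_c^\infty(U)$ equal to $1$ on $U'$, and put
$z=D(\eta v)=\eta h+[D,\eta]v$. As $z\in\cR$,
\[
 z=G_B\PP Bz=G_B\big(\PP(\eta Bh)+\PP B[D,\eta]v\big).
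\]
By Sobolev's embedding,
\[
 \|\PP(\eta Bh)\|_b\lesssim\|\PP(\eta Bh)\|_{W^{1,a}(\R^n)}
 \lesssim\|\eta Bh\|_a+\|D(\eta Bh)\|_a,
\]
and $\|v\|_{L^b(U)}\lesssim\|h\|_{L^a(U)}$ by \eqref{eq:pot}. Since $G_B$
is $L^b$-bounded, \eqref{eq:rhstep} follows. Now pass from $L^2(3Q)$ to
$L^q(2Q)$ in $n$ stages. At the $i$-th stage, apply \eqref{eq:rhstep} to
$(DB)^jh$ for $0\le j\le n-i$.
\end{proof}

\begin{lemma}\label{lem:sv}
The singular values of the restriction map $\cH^{6n}(4Q)\to\cH^{2n}(3Q)$
satisfy $s_k\lesssim k^{-2}$, uniformly in $Q$.
\end{lemma}

\begin{proof}
Let $U'\Subset U$ be as before. Accretivity and \eqref{eq:parts} with
$w=Bh$ give
\[
 \|h\|_{L^2(U')}^2\lesssim\|h\|_{\cH^1(U)}\|v\|_{L^2(U)}.
\]
Divide $U$ into $l^n$ equal cubes. If $v$ has mean zero on each of them,
then $\|v\|_{L^2(U)}\lesssim l^{-1}\|h\|_{L^2(U)}$ by Poincar\'e's
inequality and \eqref{eq:pot}. Impose this condition on the potentials of
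$(DB)^jh$ for $0\le j\le J$. We find that the restriction map
$\cH^{J+1}(U)\to\cH^J(U')$ has norm $O(l^{-1/2})$ on a subspace of
codimension at most $(J+1)Nl^n$. Its singular values are therefore
$O(k^{-1/(2n)})$. Compose $4n$ such maps and use
$s_{i+j-1}(ST)\le s_i(S)s_j(T)$.
\end{proof}

\section{A corona decomposition and its consequences}\label{sec:corona}

\begin{definition}
Let $K\ge1$ and $0<\e\le\frac12$. An $N\times N$ matrix function $\Phi$
is a \emph{$(K,\e)$-frame} on a dyadic cube $Q$ if the following hold.
\begin{enumerate}
\item[(i)] Its columns belong to $\cR(3Q)$, $DB\Phi=0$ in $3Q$, and
$\|\Phi\|_{2,3Q}\le K$.
\item[(ii)] There is a constant matrix $\hat B$ such that
\[
 |\av\Phi_P-I|+|\av{B\Phi}_P-\hat B|\le\e
\]
for all dyadic $P\subset3Q$ with $\e\ell(Q)\le\ell(P)\le\ell(Q)$.
\end{enumerate}
\end{definition}

A frame plays the role of the correctors in homogenisation.

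\begin{lemma}\label{lem:onestep}
There are an integer $\kappa\ge2$ and $\e\in(0,\frac12]$, depending only
on $n,m,\lambda,\Lambda,K$, with the following property. Let $\Phi$ be a
$(K,\e)$-frame on $Q$, and let $P\subset Q$ be dyadic with
$\ell(P)=2^{-\kappa}\ell(Q)$. Then every $h\in\cH^1(3Q)$ satisfies
\[
 \inf_{\xi\in\C^N}\|h-\Phi\xi\|_{2,3P}
 \le2^{-\kappa/2}\|h\|_{2,3Q}+\e^{-1}\ell(Q)\|DBh\|_{2,3Q}.
\]
\end{lemma}

\begin{proof}
Fix $\kappa$, and suppose that there are counterexamples
$B_j,\Phi_j,h_j$ with $\e_j\to0$. We may assume that $Q=[0,1)^n$, that
$P$ is independent of $j$, and that $\|h_j\|_{2,3Q}=1$. The left side is
at most $2^{\kappa n/2}$, so $DB_jh_j\to0$ in $L^2(3Q)$. Along a
subsequence we have the weak limits
\[
 \Phi_j\rightharpoonup I,\quad B_j\Phi_j\rightharpoonup\hat B,\quad
 h_j\rightharpoonup h,\quad B_jh_j\rightharpoonup w
\]
in $L^2(3Q)$, where $\hat B$ is constant, $h\in\cR(3Q)$ and $Dw=0$.

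Fix $\xi\in\C^N$ and put $z_j=h_j-\Phi_j\xi$. By \eqref{eq:pot} and
Rellich's theorem, the potentials of $z_j$ converge in $L^2$ to that of
$h-\xi$. Hence \eqref{eq:parts} gives, for $0\le\eta\in C_c^\infty(3Q)$,
\begin{equation}\label{eq:divcurl}
 \lim_j\int\eta\,B_jz_j\cdot\bar z_j
 =\int\eta\,(w-\hat B\xi)\cdot\overline{(h-\xi)}.
\end{equation}
We have
$\re B_jz_j\cdot\bar z_j\ge\lambda|z_j|^2\ge\lambda\Lambda^{-2}|B_jz_j|^2$.
By weak lower semicontinuity,
\[
 \lambda\max\big\{|h-\xi|^2,\Lambda^{-2}|w-\hat B\xi|^2\big\}
 \le\re(w-\hat B\xi)\cdot\overline{(h-\xi)}
\]
almost everywhere. By continuity in $\xi$, the exceptional set can be
chosen independent of $\xi$. Taking $\xi=h(x)$ gives $w=\hat Bh$. Varying
$\xi$ then shows that $\re\hat B\zeta\cdot\bar\zeta\ge\lambda|\zeta|^2$
and $|\hat B|\le\Lambda^2/\lambda$.

Write $h=(h_0,\nabla u)$ and split $\hat B$ into blocks. The equation
$D\hat Bh=0$ says that $\hat B_{00}h_0+\hat B_{01}\nabla u$ is constant
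and that
\[
 \Div(\hat B_{11}-\hat B_{10}\hat B_{00}^{-1}\hat B_{01})\nabla u=0.
\]
This Schur complement is accretive with constant $\lambda$. The interior
estimates for constant coefficient systems therefore bound $|\nabla h|$
on $2Q$ in terms of $n,m,\lambda,\Lambda$. Let $\xi$ be the value of $h$
at the centre of $P$, and use \eqref{eq:divcurl} with
$1_{3P}\le\eta\le1_{4P}$. This gives
\[
 \limsup_j\|h_j-\Phi_j\xi\|_{2,3P}\le C_02^{-\kappa},
\]
with $C_0$ independent of $\kappa$. If $C_02^{-\kappa}<2^{-\kappa/2}$,
we have a contradiction.
\end{proof}

We next show that frames exist on most cubes, whatever $B$ may be. Fix
$\ell_0\in2^{\Z}$, and let $\cD$ consist of the dyadic cubes of side at
most $\ell_0$. If $\cS\subset\cD$ contains all cubes of side $\ell_0$,
let $\pi_{\cS}Q$ be the smallest cube of $\cS$ containing $Q\in\cD$.

\begin{proposition}\label{prop:corona}
There is $K=K(n,m,\lambda,\Lambda)$ such that, for every
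$\e\in(0,\frac12]$, one can find a family $\cS$ as above, matrix
functions $\Phi_R$ on the cubes $R\in\cS$, and a division of $\cD$ into
\emph{good} and \emph{bad} cubes, with the following properties.
\begin{enumerate}
\item[\rm(i)] The bad cubes form a Carleson family, with a constant
depending only on $n,m,\lambda,\Lambda,\e$.
\item[\rm(ii)] If $Q$ is good and $R=\pi_{\cS}Q$, then $\Phi_R$ is a
$(K,\e)$-frame on $Q$, and $\pi_{\cS}Q^\sharp=R$ for every step.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: one direction.} Let $|\xi|=1$ and $S\in\cD$. Let $\cR_0$ be
the $L^2$-closure of $DC_c^\infty(S;\C^N)$. Its elements have mean zero
and lie in $\cR(S)$. The Lax--Milgram lemma gives
$b=b_S^\xi\in\xi+\cR_0$ with $Bb\perp\cR_0$. Thus $DBb=0$ in $S$ and
$\av b_S=\xi$. Since $\int_SBb\cdot\bar b=\int_SBb\cdot\bar\xi$, we also
have $\|b\|_{2,S}\le K_0:=\Lambda/\lambda$.

Select the maximal dyadic $Q\subset S$ for which
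\[
 \re\av b_Q\cdot\bar\xi<\tfrac12\qquad\text{or}\qquad
 \|b\|_{2,Q}>K_1:=3K_0^2.
\]
If $E$ is the union of the selected cubes of the first kind, then
\[
 |S|=\re\int_Sb\cdot\bar\xi
 \le\tfrac12|S|+K_0|S|^{1/2}|S\setminus E|^{1/2},
\]
so $|S\setminus E|\ge|S|/(4K_0^2)$. Those of the second kind have total
measure at most $|S|/(9K_0^2)$. Hence the selected cubes leave a fixed
proportion of $S$ uncovered. Start with the cubes of side $\ell_0$ and
repeat the construction in every selected cube. This produces a Carleson
family $\cS^\xi$.

\emph{Step 2: all directions.} Let $\Xi$ be a finite $1/(4K_1)$-net in
the unit sphere of $\C^N$. The family $\cS_1=\bigcup_{\xi\in\Xi}\cS^\xi$
is Carleson. For $S\in\cS_1$, let $Z_S$ be the matrix function on $S$
whose columns are the restrictions of $b^\xi_{\pi_{\cS^\xi}S}$,
$\xi\in\Xi$.

Suppose that $\pi_{\cS_1}Q=S$. Then no column meets its stopping
conditions on $Q$, and in particular $\|Z_S\|_{2,Q}\lesssim1$. Given a
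unit vector $\zeta$, consider the column belonging to a nearest point of
$\Xi$. It shows that $|\av{Z_S}_Q^*\zeta|\ge\frac12-\frac14$. So
$\av{Z_S}_Q$ has a right inverse of norm at most $4$.

\emph{Step 3: freezing the averages.} Put $Y_S=(Z_S,BZ_S)$, with the
Euclidean norm on its entries. Define $\cS\supset\cS_1$ from the top
down, as follows. A cube $Q\notin\cS_1$ with $\pi_{\cS_1}Q=S$ is put in
$\cS$ if
\[
 |\av{Y_S}_Q-\av{Y_S}_R|>\e/8,
\]
where $R$ is the smallest cube of $\cS$ strictly containing $Q$.

Fix $T\in\cD$, let $S=\pi_{\cS_1}T$, and consider the cubes $Q\in\cS$
with $Q\subset T$ and $\pi_{\cS_1}Q=S$. The maximal ones have total
measure at most $|T|$. Martingale increments between stopping times are
orthogonal, so the others have total measure at most
\[
 64\e^{-2}\int_T|Y_S|^2\lesssim\e^{-2}|T|.
\]
Apply this to a given cube and to all its subcubes in $\cS_1$. It follows
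that $\cS$ is Carleson.

For $R\in\cS$ and $S=\pi_{\cS_1}R$, let $\Phi_R=Z_SV$, where $V$ is the
right inverse of $\av{Z_S}_R$ from Step 2. Whenever $\pi_{\cS}P=R$, we
have
\begin{equation}\label{eq:frozen}
 \|\Phi_R\|_{2,P}\le K,\qquad
 |\av{\Phi_R}_P-I|+|\av{B\Phi_R}_P-\av{B\Phi_R}_R|\le\e,
\end{equation}
with $K$ independent of $\e$.

\emph{Step 4: the bad cubes.} Call $Q$ good if $\pi_{\cS}P=\pi_{\cS}Q$
for all dyadic $P\subset3Q$ with $\e\ell(Q)\le\ell(P)\le\ell(Q)$. Then
(ii) follows from \eqref{eq:frozen}.

If $Q$ is bad because of $P$, then one of $\pi_{\cS}P$ and $\pi_{\cS}Q$
fails to contain $P\cup Q$. So there is $R\in\cS$ with
$\ell(R)\ge\e\ell(Q)$ such that $3Q$ meets both $R$ and its complement.
For fixed $R$, such cubes $Q$ have total measure at most
\[
 C\sum_{s\in2^{\Z},\,s\le\ell(R)/\e}s(\ell(R)+s)^{n-1}
 \lesssim\e^{-n}|R|.
\]
Now let $T$ be dyadic. If $3Q\subset T$, then $R\subset T$, and we sum
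over $R$ using Step 3. The remaining cubes $Q\subset T$ touch the
boundary of $T$ and have total measure $O(|T|)$. This proves (i).
\end{proof}

From now on we take $K$ from Proposition \ref{prop:corona} and then $\e$
from Lemma \ref{lem:onestep}. For $Q\in\cD$, let $\cG(Q)$ consist of the
dyadic $P\subset Q$ such that all dyadic cubes between $P$ and $Q$,
including these two, are good. All cubes in $\cG(Q)$ have the same frame.

\begin{proposition}\label{prop:holder}
Let $2\le q<q_+(B)$, let $Q$ be good with frame $\Phi$, and let
$\|h\|_{\cH^{2n}(3Q)}\le1$. For each $P\in\cG(Q)$ there is $\xi\in\C^N$
with
\[
 \|h-\Phi\xi\|_{q,P}\lesssim(\ell(P)/\ell(Q))^{1/2}.
\]
\end{proposition}

\begin{proof}
Assume $\ell(Q)=1$, and let $Q=P_0\supset P_1\supset\cdots$ be the finite
chain of dyadic cubes ending with $P$. For $g\in\cH^1(3Q)$, put
\[
 \sigma_i(g)=\|g\|_{2,3P_i},\qquad
 e_i(g)=\min_\xi\|g-\Phi\xi\|_{2,3P_i},
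\]
and let $\xi_i$ be a minimiser. Clearly $e_{i+1}(g)\le2^{n/2}e_i(g)$.
Lemma \ref{lem:onestep}, applied to $g-\Phi\xi_i$, gives
$e_{i+\kappa}(g)\le2^{-\kappa/2}e_i(g)+C2^{-i}\sigma_i(DBg)$. By
iteration,
\begin{equation}\label{eq:excess}
 e_i(g)\lesssim2^{-i/2}\sigma_0(g)
 +\sum_{l\le i}2^{-(i-l)/2}\,2^{-l}\sigma_l(DBg).
\end{equation}
The frame conditions imply $\|\Phi\xi\|_{2,3P_i}\eqsim|\xi|$. Therefore
$|\xi_0|\lesssim\sigma_0(g)$ and $|\xi_{i+1}-\xi_i|\lesssim e_i(g)$, and
summing \eqref{eq:excess} yields
\[
 \sigma_i(g)\le e_i(g)+K|\xi_i|
 \lesssim\sigma_0(g)+\sum_{l\le i}2^{-l}\sigma_l(DBg).
\]
Consequently, if $\sigma_0(g)\lesssim1$ and $\sigma_l(DBg)\lesssim2^{al}$
for all $l$, then $\sigma_i(g)\lesssim2^{i\max\{a-1/2,0\}}$ for all $i$.

Start from the trivial bound $\sigma_l((DB)^{2n}h)\lesssim2^{nl/2}$ and
use this implication repeatedly. We obtain $\sigma_i((DB)^jh)\lesssim1$
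for $0\le j\le n$. Now \eqref{eq:excess} gives $e_i(h)\lesssim2^{-i/2}$.
Finally, by Lemma \ref{lem:rh},
\[
 \|h-\Phi\xi_i\|_{q,P_i}
 \lesssim e_i(h)+\sum_{j=1}^n2^{-ij}\sigma_i((DB)^jh)
 \lesssim2^{-i/2}.\qedhere
\]
\end{proof}

\section{Main estimate}\label{sec:main}

For a dyadic cube $Q$, let $\cM_Q(B)$ be the Hilbert space of
\emph{molecules}. These are the functions $h\in\cR$ in the domain of
$(DB)^{6n}$ which have integral zero and satisfy
\[
 \|h\|_{\cM_Q(B)}^2:=\frac1{|Q|}\sum_{j=0}^{6n}\int
 \Big(1+\frac{d(x,Q)}{\ell(Q)}\Big)^{2n+4}
 |(\ell(Q)DB)^jh|^2\ud x<\infty.
\]
By Lemma \ref{lem:sv}, the restriction map
$\cM_Q(B)\to\cH^{2n}(3(Q\dotplus\nu))$ has singular values
\begin{equation}\label{eq:molsv}
 s_k\lesssim(1+|\nu|)^{-n-2}k^{-2}.
\end{equation}

Let $q_+(B)'<p<\infty$ and $f\in(L^2\cap L^p)(\R^n;\C^N)\otimes X$. Our
aim is to estimate the pairings of $f$ with all molecules at once. Choose
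exponents with
\[
 2<q<q_+(B),\qquad q'<r<r_1<p.
\]
Since only finite families of cubes have to be considered, we may assume
that their sides lie between two dyadic numbers $\ell_1\le\ell_0$. We use
the decomposition of Section \ref{sec:corona} and declare, in addition,
all cubes of side $\ell_1$ to be bad. This increases the Carleson
constant by at most one. No constant below depends on $\ell_0$ or
$\ell_1$.

Regard $f$ as a row vector. If $Q\in\cD$ or its parent is good, define
the twisted average
\[
 F_Q=\av{f\Phi}_Q\av\Phi_Q^{-1}\in X^N,\qquad\Phi=\Phi_{\pi_{\cS}Q},
\]
so that
\begin{equation}\label{eq:cancel}
 \int_Q(f-F_Q)\Phi=0.
\end{equation}
For the other cubes put $F_Q=0$. By Lemma \ref{lem:rh},
$\|\Phi\|_{q,2Q}\lesssim1$ if $Q$ is good. Hence
\begin{equation}\label{eq:Fsize}
 \|F_Q\|\lesssim\|f\|_{r,Q},\qquad Q\in\cD.
\end{equation}

\begin{lemma}\label{lem:twist}
For every step, $\tn{F_{Q^\sharp}-F_Q}_p\lesssim\|f\|_p$.
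\end{lemma}

\begin{proof}
Write $\delta_Q=F_{Q^\sharp}-F_Q$. The cubes $Q$ for which $Q$ or
$Q^\sharp$ is bad form a Carleson family. By \eqref{eq:Fsize},
$\|\delta_Q\|\lesssim\inf_QM_rf$. The terms $Q=S$ in Lemma \ref{lem:carl}
show that these cubes contribute $O(\|f\|_p)$.

It remains to consider a finite family $\mathscr F$ of cubes for which
both $Q$ and $Q^\sharp$ are good. We first prove that, for every good
cube $T$,
\begin{equation}\label{eq:tree}
 \Big\|\sum_{Q\in\mathscr F\cap\cG(T)}\gamma_Q1_Q\delta_Q\Big\|_1
 \lesssim|T|\,\|f\|_{r,3T}.
\end{equation}
The term $Q=T$ is covered by \eqref{eq:Fsize}. Let $\Phi$ be the frame of
$T$ and let $g=1_{2T}f\Phi$. Define $b>1$ by $1/b=1/r+1/q$. Then
$\|g\|_b\lesssim|T|^{1/b}\|f\|_{r,3T}$. For the other terms we have
$Q^\sharp\subset2T$ and
\[
 \delta_Q=(\av g_{Q^\sharp}-\av g_Q)\av\Phi_{Q^\sharp}^{-1}
 +\av g_Q\beta_Q,\qquad
 \beta_Q=\av\Phi_{Q^\sharp}^{-1}-\av\Phi_Q^{-1}.
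\]
Both inverses have norm at most $2$. The scalar $L^2$ case of Lemma
\ref{lem:umd}(c), applied to $1_{3P}\Phi$, therefore gives
\[
 \sum_{Q\in\cG(T),\,Q\subset P}|\beta_Q|^2|Q|
 \lesssim\int_{3P}|\Phi|^2\lesssim|P|,\qquad P\in\cG(T).
\]
For other dyadic $P\subset T$ the sum is empty. We may thus apply Lemma
\ref{lem:umd}(c),(d) in $L^b$ and the contraction principle, entry by
entry. They bound the $L^b$-norm of the sum over $Q\ne T$ by $C\|g\|_b$.
H\"older's inequality on $T$ gives \eqref{eq:tree}.

Now let $P$ be any dyadic cube. Let $\cC$ consist of the good cubes
$T\subset P$ whose parent is not a good cube contained in $P$. Such a
cube equals $P$, has side $\ell_0$, or is the child of a bad cube. Hence
$\cC$ is Carleson. The families $\cG(T)$, $T\in\cC$, partition the good
subcubes of $P$. By \eqref{eq:tree} and Lemma \ref{lem:carl},
\[
 \Big\|\sum_{Q\in\mathscr F,\,Q\subset P}\gamma_Q1_Q\delta_Q\Big\|_1
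 \lesssim\int_PM_r(1_{3P}f)\lesssim|P|\,\|f\|_{r_1,3P}.
\]
The sum over all other cubes is constant on $P$. So the dyadic sharp
maximal function of
$x\mapsto\|\sum_{Q\in\mathscr F}\gamma_Q1_Q(x)\delta_Q\|_{L^2(\Omega;X^N)}$
is at most $CM_{r_1}f$. As $p>r_1$, the Fefferman--Stein inequality
finishes the proof.
\end{proof}

\begin{lemma}\label{lem:high}
Suppose that $\|h_Q\|_{\cH^{2n}(3Q)}\le1$ for all $Q$ with
$\ell_1\le\ell(Q)\le\ell_0$. Then
\[
 \tn{\av{(f-F_Q)\cdot h_Q}_Q}_p\lesssim\|f\|_p.
\]
\end{lemma}

\begin{proof}
Put $\Delta_P=\sum_{P'}(F_{P'}-F_P)1_{P'}$, where $P'$ runs over the
children of $P$, and $d_s=\sum_{\ell(P)=s}\Delta_P$. By Lemma
\ref{lem:twist} and the contraction principle,
\begin{equation}\label{eq:ds}
 \Big\|\sum_{\ell_1\le s\le\ell_0}\gamma_sd_s\Big\|_p\lesssim\|f\|_p.
\end{equation}
Let $\cL(Q)$ be the family of maximal bad cubes contained in $Q$. It is a
finite partition of $Q$, and
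\begin{equation}\label{eq:split}
 (f-F_Q)1_Q=\sum_{P\in\cG(Q)}\Delta_P+\sum_{S\in\cL(Q)}(f-F_S)1_S.
\end{equation}
For $P\in\cG(Q)$, let $h_{Q,P}=h_Q-\Phi\xi$, with $\xi$ given by
Proposition \ref{prop:holder}.

Consider the terms of the first sum with $\ell(P)=2^{-i}\ell(Q)$. By
\eqref{eq:cancel} for $P$ and its children, $\int\Delta_P\Phi=0$. Hence
$\int\Delta_P\cdot h_Q=\int\Delta_P\cdot h_{Q,P}$. Let $a_{Q,i}$ equal
$\av{h_{Q,P}}_{P'}$ on each child $P'$ of such a cube $P$, and let it
vanish elsewhere. Then
\[
 \|a_{Q,i}\|_\infty\lesssim2^{-i/2},
\]
and these terms contribute $\av{d_{2^{-i}\ell(Q)}\cdot a_{Q,i}}_Q$. Lemma
\ref{lem:umd}(a), the contraction principle and \eqref{eq:ds} give
\[
 \tn{\av{d_{2^{-i}\ell(Q)}\cdot a_{Q,i}}_Q}_p\lesssim2^{-i/2}\|f\|_p,
\]
which is summable over $i\ge0$.

For the second sum in \eqref{eq:split}, we claim that
\[
 \Big\|\int_S(f-F_S)\cdot h_Q\Big\|_X
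 \lesssim|S|\Big(\frac{\ell(S)}{\ell(Q)}\Big)^{1/2}\inf_SM_rf.
\]
If $S=Q$, this follows from H\"older's inequality, \eqref{eq:Fsize} and
Lemma \ref{lem:rh}. Otherwise the parent $P$ of $S$ belongs to $\cG(Q)$.
By \eqref{eq:cancel} we may then replace $h_Q$ by $h_{Q,P}$, and
Proposition \ref{prop:holder} gives the claim. By the triangle inequality
and Lemma \ref{lem:carl}, these terms contribute
$O(\|M_rf\|_p)=O(\|f\|_p)$.
\end{proof}

\begin{proposition}\label{prop:main}
Let $q_+(B)'<p<\infty$, and define $T_Q:\cM_Q(B)\to X$ by
$T_Qh=|Q|^{-1}\int f\cdot h$. Then $\tn{T_Q}_p\lesssim\|f\|_p$.
\end{proposition}

\begin{proof}
Since molecules have integral zero,
$T_Q=\sum_{\nu\in\Z^n}(T'_{Q,\nu}+T''_{Q,\nu})$, where
\[
 T'_{Q,\nu}h=\av{(f-F_{Q\dotplus\nu})\cdot h}_{Q\dotplus\nu},\qquad
 T''_{Q,\nu}h=(F_{Q\dotplus\nu}-F_Q)\cdot\av h_{Q\dotplus\nu}.
\]
Fix $\nu$ and insert the singular value decomposition of the restriction
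map in \eqref{eq:molsv}. This writes $T'_{Q,\nu}$ as a sum of rank one
operators. The $k$-th of them is a functional of norm
$O((1+|\nu|)^{-n-2}k^{-2})$ times a vector
$\av{(f-F_P)\cdot h_{P,k}}_P$, where $P=Q\dotplus\nu$ and
$\|h_{P,k}\|_{\cH^{2n}(3P)}\le1$. For each $k$ use the ideal property,
Lemma \ref{lem:umd}(b) and Lemma \ref{lem:high}. Summing over $k$, we get
\[
 \tn{T'_{Q,\nu}}_p\lesssim(1+|\nu|)^{-n-2}\log(2+|\nu|)\,\|f\|_p.
\]
Next, the map $h\mapsto\av h_{Q\dotplus\nu}$ has norm
$O((1+|\nu|)^{-n-2})$. Telescope $F_{Q\dotplus\nu}-F_Q$ along $O(|\nu|)$
steps. Lemmas \ref{lem:umd}(b) and \ref{lem:twist} give
\[
 \tn{T''_{Q,\nu}}_p\lesssim(1+|\nu|)^{-n-1}\log(2+|\nu|)\,\|f\|_p.
\]
Both bounds are summable over $\Z^n$.
\end{proof}

\section{Hardy spaces and functional calculus for $DB$}\label{sec:hardy}

A family $(\psi_t)$ of holomorphic functions on $S_\theta$, depending
continuously on $t$, is said to have \emph{order $M$ with constant $\mu$}
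if
\[
 |\psi_t(z)|\le\mu\min\{|tz|,|tz|^{-1}\}^M.
\]
For a dyadic cube $Q$, put $W_Q=3Q\times(\ell(Q)/2,\ell(Q)]$ and
$H_Q=L^2(W_Q,\ud y\ud t/t^{n+1};\C^N)$. The boxes $W_Q$ with $Q\ni x$ are
disjoint and cover $\Gamma(x)$.

\begin{lemma}\label{lem:mol}
Let $(\psi_t)_{\ell(Q)/2<t\le\ell(Q)}$ have order $6n+1$ with constant
$\mu$. There is an operator $J_Q:H_Q\to\cM_Q(B^T)$ of norm $O(\mu)$ such
that
\[
 \iint_{W_Q}\psi_t(DB)f\cdot g\,\frac{\ud y\ud t}{t^{n+1}}
 =\frac1{|Q|}\int Bf\cdot J_Qg,\qquad f\in L^2,\ g\in H_Q.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:transpose}, the identity holds with
\[
 J_Qg=|Q|\int_{\ell(Q)/2}^{\ell(Q)}
 \psi_t(DB^T)(B^T)^{-1}g(\cdot,t)\frac{\ud t}{t^{n+1}}.
\]
For $-1\le j\le6n$, the function $(tz)^j\psi_t(z)$ is bounded by
$\mu\min\{|tz|^{n+4},|tz|^{-1}\}$. The corresponding operators therefore
satisfy off-diagonal estimates of order $n+3$ at the scale $t$, with
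constant $O(\mu)$. This follows by inserting the resolvent estimates in
the Cauchy integral, as in \cite[Lemma 7.3]{HNP}. Summing over dyadic
annuli around $Q$, the cases $j\ge0$ give the bound for the molecular
norm. The case $j=-1$ shows that $J_Qg=Dw$ with $w\in L^1$. As also
$Dw\in L^1$, its integral is zero.
\end{proof}

\begin{theorem}\label{thm:square}
Let $X$ be a UMD space and $f\in L^2(\R^n;\C^N)\otimes X$.
\begin{enumerate}
\item[\rm(i)] If $q_-(B)<p<\infty$ and $(\psi_t)_{t>0}$ has order $6n+1$
with constant $\mu$, then
\[
 \|\psi_t(DB)f\|_{T^{p,2}(X)}\lesssim\mu\|f\|_p.
\]
\item[\rm(ii)] Let $\psi(z)=(z/(1+z^2))^{10n+2}$. If $1<p<q_+(B)$ and
$f\in\cR\otimes X$, then
\[
 \|f\|_p\lesssim\|\psi(tDB)f\|_{T^{p,2}(X)}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By the ideal property and monotone convergence, the left side of (i) is
at most $\tn{1_{W_Q}\psi_t(DB)f}_p$. Apply Lemma \ref{lem:mol}, the ideal
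property, and Proposition \ref{prop:main} for the matrix $B^T$ and the
function $Bf$. This is allowed because $q_+(B^T)'=q_-(B)$.

For (ii), let $g\in(L^2\cap L^{p'})\otimes X^*$. Calder\'on's reproducing
formula in $L^2$ gives
\[
 \int f\cdot g=c\iint\psi(tDB)f\cdot\psi(tB^TD)g\,\frac{\ud y\ud t}t.
\]
Multiplication by $B^T(y)$ is bounded on tent spaces, by the ideal
property. Since $X^*$ is UMD and $p'>q_-(B^T)$, part (i) and
\eqref{eq:transpose} show that
$\|\psi(tB^TD)g\|_{T^{p',2}(X^*)}\lesssim\|g\|_{p'}$. Now use
\eqref{eq:dual} and take the supremum over $\|g\|_{p'}\le1$.
\end{proof}

The Hardy space $H^p_{DB}(\C^N;X)$ of \cite{HNP} is the completion, for
the norm $\|\psi(tDB)f\|_{T^{p,2}(X)}$, of the set of $f\in\cR\otimes X$
for which this norm is finite. By \cite[Theorem 7.10]{HNP}, all
non-degenerate functions $\psi$ with sufficient decay give the same
space, so we may use the one above.

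\begin{theorem}\label{thm:calculus}
Let $X\ne\{0\}$ be a UMD space and $1<p<\infty$. The following are
equivalent.
\begin{enumerate}
\item[\rm(i)] The Hodge projection $G_BB$ is bounded on scalar $L^p$;
that is, $q_-(B)<p<q_+(B)$.
\item[\rm(ii)] For all $\phi\in H^\infty(S_\theta)$ and
$f\in(L^2\cap L^p)(\R^n;\C^N)\otimes X$,
\[
 \|\phi(DB)f\|_{L^p(\R^n;X^N)}
 \lesssim\|\phi\|_\infty\|f\|_{L^p(\R^n;X^N)}.
\]
\end{enumerate}
In this case $H^p_{DB}(\C^N;X)=\PP L^p(\R^n;X^N)$, with equivalent norms.
For $p=2$ these statements always hold, with constants depending only on
$n,m,\lambda,\Lambda,X,\theta$ and the $L^2$ resolvent bounds of $DB$.
\end{theorem}

\begin{proof}
Assume (i). Apply Theorem \ref{thm:square}(ii) to $\phi(DB)f$, and then
Theorem \ref{thm:square}(i) with $\psi_t(z)=\phi(z)\psi(tz)$. This gives
(ii). The same two estimates show that the Hardy norm and the $L^p$-norm
are equivalent on $\cR\otimes X$. As $(\cR\cap L^p)\otimes X$ is dense in
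$\PP L^p(\R^n;X^N)$, the identification follows. For $p=2$, the exponent
$q$ in Section \ref{sec:main} can be taken from Meyers' expansion.
Conversely, (ii) with $\phi=1$, restricted to a one-dimensional subspace
of $X$, is (i).
\end{proof}

\section{Divergence form operators}\label{sec:div}

We now specialise to $B=I\oplus A$, so that
\[
 DB=\begin{pmatrix}0&-\Div A\\ \nabla&0\end{pmatrix}.
\]
This is the operator studied in \cite[Section 8]{HNP}. Its square acts on
the first component as $L=-\Div A\nabla$, and
$G_B=I\oplus(-\nabla L^{-1}\Div)$. Thus $q_\pm(L)=q_\pm(B)$. The number
$q_+(L)$ agrees with the one defined in \cite{Aus} through the gradient
of the semigroup; see \cite[Chapter 13]{AE}.

Theorem \ref{thm:calculus} already gives \eqref{eq:kato} for
$q_-(L)<p<q_+(L)$. To reach the whole scalar range, we follow the
extrapolation method of \cite{Aus,BK}. Lemma \ref{lem:sv} allows us to
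use it for $X$-valued functions.

Recall that $p_\pm(L)$ are the endpoints of the interval of
$p\in(1,\infty)$ for which $(e^{-tL})_{t>0}$ is uniformly bounded on
scalar $L^p$. Fix $p_-(L)<a<2$. It is known \cite{Aus,AE} that
\[
 \|1_Ee^{-t^2L}1_F\|_{L^a\to L^2}
 \lesssim t^{n/2-n/a}e^{-c\,d(E,F)^2/t^2}.
\]
The Laplace transform formula for powers of the resolvent turns this into
\begin{equation}\label{eq:LaL2}
 \|1_E(I+s^2L)^{-n}1_F\|_{L^a\to L^2}
 \lesssim s^{n/2-n/a}e^{-c\,d(E,F)/s}.
\end{equation}
We shall use the following consequence of the triangle inequality. A
nuclear operator from $L^a$ to a space $L^2(\mu)$ extends from $L^a(X)$
to both $L^2(\mu;X)$ and $\gamma(L^2(\mu),X)$, with bounds controlled by
its nuclear norm.

\begin{lemma}\label{lem:nuclear}
Let $u\in L^2(\R^n;\C^m)\otimes X$.
\begin{enumerate}
\item[\rm(i)] If $P$ is dyadic and $(\psi_t)_{\ell(P)/2<t\le\ell(P)}$ has
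order $8n+1$ with constant $\mu$, then
\[
 \|1_{W_P}\psi_t(DB)(u,0)\|_\gamma
 \lesssim\mu\sum_\nu(1+|\nu|)^{-n-2}\|u\|_{a,P\dotplus\nu}.
\]
\item[\rm(ii)] Let $\sigma$ be a rational function with poles only at
$\pm i$ and with $\sigma(z)=O(|z|^{-8n})$ at infinity. If $u$ is
supported in a cube $Q$, then
\[
 \|\sigma(\ell(Q)DB)(u,0)\|_{2,Q\dotplus\nu}
 \lesssim(1+|\nu|)^{-2n}\|u\|_{a,Q}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use normalised measure on every cube.

(i) Let $s=\ell(P)$ and $\tilde\psi_t(z)=\psi_t(z)(1+s^2z^2)^n$. This
family has order $6n+1$. By Lemma \ref{lem:mol}, \eqref{eq:molsv} and
transposition, the scalar operator $f\mapsto1_{W_P}\tilde\psi_t(DB)f$
from $L^2(P\dotplus\nu')$ to $H_P$ has nuclear norm
$O(\mu(1+|\nu'|)^{-n-2})$. Compose it with $(I+s^2L)^{-n}$. By
\eqref{eq:LaL2}, the latter has norm $O(e^{-c|\nu-\nu'|})$ from
$L^a(P\dotplus\nu)$ to $L^2(P\dotplus\nu')$. Extend each composition to
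$X$-valued functions and sum over $\nu'$ and $\nu$.

(ii) For $0\le j\le6n$, the function $z^j\sigma(z)(1+z^2)^n$ is a
polynomial in $(1\pm iz)^{-1}$. It therefore yields off-diagonal
estimates of every order. Note also that $(u,0)$ belongs to
$\cR\otimes X$, which is invariant under the resolvents. Together with
\eqref{eq:LaL2}, this shows that the scalar operator
$u\mapsto\sigma(\ell(Q)DB)(u,0)$ has norm $O((1+|\nu|)^{-2n})$ from
$L^a(Q)$ to $\cH^{6n}(4(Q\dotplus\nu))$. By Lemma \ref{lem:sv}, it is
nuclear into $L^2(Q\dotplus\nu)$ with the same bound.
\end{proof}

\begin{proposition}\label{prop:extra}
Let $p_-(L)<p<\infty$, and let $(\psi_t)_{t>0}$ have order $10n+2$ with
constant $1$. Then
\[
 \|\psi_t(DB)f\|_{T^{p,2}(X)}\lesssim\|f\|_p,\qquad f\in\cR\otimes X.
\]
\end{proposition}

\begin{proof}
For $p\ge2$ this is contained in Theorem \ref{thm:square}. Let
$p_-(L)<a<p<2$, and write $\cA f(x)=\|1_{\Gamma(x)}\psi_t(DB)f\|_\gamma$.
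It suffices to prove
\begin{equation}\label{eq:weak}
 |\{\cA f>\alpha\}|\lesssim\alpha^{-a}\|f\|_a^a,
 \qquad f\in(\cR\cap L^a)\otimes X,
\end{equation}
for then Marcinkiewicz interpolation applies to $f\mapsto\cA\PP f$.

Write $f=(f_0,\nabla u)$ and let $O=\{M_af>\alpha\}$, so that
$|O|\lesssim\alpha^{-a}\|f\|_a^a$. Take a Whitney partition of unity
$(\chi_i)$ of $O$, subordinate to cubes $Q_i\subset O$ of bounded
overlap, and put $l_i=\ell(Q_i)$. Define
\[
 u_{i,0}=\chi_if_0,\qquad u_{i,1}=l_i^{-1}\chi_i(u-\av u_{Q_i}),\qquad
 b_{i,j}=(l_iDB)^j(u_{i,j},0)\quad(j=0,1).
\]
A fixed dilate of $Q_i$ meets the complement of $O$. By Poincar\'e's
inequality, $\|u_{i,j}\|_{a,Q_i}\lesssim\alpha$, and $\sum b_{i,j}$
converges in $L^2$.

Let $g=f-\sum b_{i,j}$. It equals $f$ outside $O$, and it equals
$(0,\sum_i(\av u_{Q_i}-\av u_{Q_k})\nabla\chi_i)$ on $Q_k$. Another use
of Poincar\'e's inequality gives $\|g\|_\infty\lesssim\alpha$. Hence
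$\|g\|_2^2\lesssim\alpha^{2-a}\|f\|_a^a$.

Put $\rho(z)=(1-(1+z^2)^{-5n})^n$ and $h_{i,j}=(I-\rho(l_iDB))b_{i,j}$.
Lemma \ref{lem:nuclear}(ii) applies with $\sigma(z)=z^j(1-\rho(z))$. For
$\varphi\ge0$ it gives
\[
 \sum_{i,j}\int\|h_{i,j}\|\varphi
 \lesssim\alpha\sum_i|Q_i|\inf_{Q_i}M_2\varphi
 \lesssim\alpha\int_OM_2\varphi
 \lesssim\alpha|O|^{1/2}\|\varphi\|_2,
\]
where the last step uses the weak type $(2,2)$ of $M_2$. Thus
$\|g+\sum h_{i,j}\|_2^2\lesssim\alpha^{2-a}\|f\|_a^a$. This part of $f$
is handled by the $L^2$ estimate for $\cA$.

To finish the proof of \eqref{eq:weak}, it is now enough to show that
\begin{equation}\label{eq:bad}
 \int_{\R^n\setminus7Q_i}\cA(\rho(l_iDB)b_{i,j})\lesssim\alpha|Q_i|.
\end{equation}
Fix $i,j$ and write $Q,l,w$ for $Q_i,l_i,u_{i,j}$. We have
$|\rho(z)|\lesssim\min\{1,|z|^{2n}\}$. So, for $s/2<t\le s$, the family
$\psi_t(z)(lz)^j\rho(lz)$ has order $8n+1$ with constant
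$\mu_s\lesssim\min\{l/s,(l/s)^{2n}\}$. By Lemma \ref{lem:nuclear}(i), the
left side of \eqref{eq:bad} is at most a constant times
\[
 \sum_{s\in2^{\Z}}\mu_s\sum_{\ell(P)=s,\ P\not\subset7Q}|P|
 \sum_\nu(1+|\nu|)^{-n-2}\|w\|_{a,P\dotplus\nu}.
\]
For $s>l$, at most $2^n$ cubes of side $s$ meet $Q$, and the term with
index $s$ is $O((l/s)^{2n}s^n\alpha)$. For $s\le l$, only $|\nu|\ge l/s$
contribute, and $\sum_{\ell(P)=s}|P|\|w\|_{a,P}\lesssim\alpha|Q|$ by
H\"older's inequality. The term is then $O((l/s)(s/l)^2\alpha|Q|)$.
Summing over $s$ proves \eqref{eq:bad}.
\end{proof}

\begin{theorem}\label{thm:kato}
Let $A$ be bounded, measurable and uniformly accretive, let
$L=-\Div A\nabla$, and let $X$ be a UMD space.
\begin{enumerate}
\item[\rm(i)] If $p_-(L)<p<q_+(L)$, then
$H^p_{DB}(\C^N;X)=\PP L^p(\R^n;X^N)$ and
\[
 \|\sqrt Lu\|_{L^p(\R^n;X^m)}\eqsim\|\nabla u\|_{L^p(\R^n;X^{mn})},
 \qquad u\in H^1(\R^n;\C^m)\otimes X.
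\]
\item[\rm(ii)] If $p_-(L)<p<p_+(L)$, then $L$ has a bounded
$H^\infty$-calculus on $L^p(\R^n;X^m)$, on every sector whose angle
exceeds the angle of accretivity of $A$.
\item[\rm(iii)] If $q_-(L)<p<q_+(L)$, then $\nabla L^{-1}\Div$ is bounded
on $L^p(\R^n;X^{mn})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $p_-(L)<p<q_+(L)$. Argue as in Theorem \ref{thm:calculus}, with
Proposition \ref{prop:extra} in place of Theorem \ref{thm:square}(i).
This gives the identification of the Hardy space and the estimate
\begin{equation}\label{eq:range}
 \|\phi(DB)f\|_p\lesssim\|\phi\|_\infty\|f\|_p,\qquad f\in\cR\otimes X.
\end{equation}
For $\phi(z)=z/\sqrt{z^2}$, the operator $\phi(DB)$ interchanges
$(\sqrt Lu,0)$ and $(0,\nabla u)$. Both belong to $\cR\otimes X$, so (i)
follows.

In the present block case, $2\omega$ is at most the angle of accretivity
of $A$ \cite{AKM}. Taking $\phi(z)=\varphi(z^2)$ and $f=(f_0,0)$ in
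\eqref{eq:range} proves (ii) for $p\le2$. The case $p>2$ follows by
duality, since $p_+(L)'=p_-(L^T)$. Finally, (iii) is Theorem
\ref{thm:calculus} with $\phi=1$.
\end{proof}

\end{document}
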